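\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\km}{\mathfrak m}
\newcommand{\kr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\wgt}{wt}

\begin{document}
\title{The local limit theorem on nilpotent Lie groups:\\ moments, lattices and uniformity}
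\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the local limit theorem on simply connected nilpotent Lie groups for measures that may be biased, and may be lattice, non-lattice or mixed. A second moment suffices, and the estimate is uniform over all two-sided translates, if the walk is centered, discrete or spread out, or if the group is Carnot or has step at most $3$. In general the answer involves an integer $\Delta$, which we call the defect. A moment of order $\max(2,1+\Delta/2)$ suffices, with uniformity slightly beyond the ballistic scale. Counterexamples show that the order cannot be lowered below $\Delta/2$, and that full two-sided uniformity fails for some finitely supported measures in step $4$.
\end{abstract}

\section{Introduction}

Let $S_N=X_1\cdots X_N$ be a product of independent random elements with law $\mu$ in a simply connected nilpotent Lie group $G$. A \emph{local limit theorem} (LLT) estimates the probability that $S_N$ falls in a translate of a fixed compact set. For $G=\R^n$, the theorems of Gnedenko and Stone \cite{St} require only a second moment, cover lattice and non-lattice measures alike, and are uniform over all translates. How much of this remains true on $G$?

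For centered measures with no density, an LLT was obtained by Breuillard \cite{Br} and Diaconis--Hough \cite{DH} on the Heisenberg group, and by Hough \cite{Ho} in every step. B\'enard and Breuillard \cite[Theorem 1.2]{BB2} then treated biased measures. They assume that $\mu$ is non-lattice and has a moment of order greater than $d+2$, where $d$ is the homogeneous dimension of the walk. Their estimate is uniform over two-sided translates of the test function when one of the two translations is moderate. They leave open the lattice case, and whether uniformity holds over all translates.

In the first part of this paper we remove the non-lattice hypothesis, lower the moment condition and enlarge the range of uniformity. In the main cases we obtain the exact analogue of the abelian theorem. In the second part we show that this analogue is false in general.

\subsection{The central limit theorem}

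We identify $G$ with its Lie algebra $\g$, but write $e^{tX}$ for $tX$ seen as a group element, and $1$ for the identity. Let $\g_j$ and $G_j$ be the lower central series and $s$ the step. We assume that the projection $\mu_{ab}$ of $\mu$ to $\g/\g_2$ has a mean, the \emph{drift}, and is \emph{non-degenerate}, meaning that it lies in no affine hyperplane. For a lift $X\in\g$ of the drift, the \emph{weight filtration} of \cite{BB1} is
\[
\g^{(0)}=\g^{(1)}=\g,\qquad \g^{(b+1)}=[\g,\g^{(b)}]+[X,\g^{(b-1)}].
\]
Choose complements $\g^{(b)}=\km^{(b)}\oplus\g^{(b+1)}$ with $X\in\km^{(1)}$, and Euclidean norms on them (see \S\ref{s:gauge}). Writing $x=\sum_b x^{(b)}$, put
\[
D_rx=\sum_{b\ge1} r^bx^{(b)},\qquad |x|=\max\big(1,\max_b\|x^{(b)}\|^{1/b}\big),\qquad d=\sum_{b\ge1}\dim\g^{(b)}.
\]
We say that $\mu$ has a moment of order $p$ if $\int|x|^p\,d\mu<\infty$. \emph{A moment of order $2$ is assumed throughout.} The central limit theorem \cite[Theorem 1.1 and Proposition 3.8]{BB1} states that
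\begin{equation}\label{clt}
D_{1/\sqrt N}(S_Ne^{-NX})\longrightarrow Y\quad\text{in law},
\end{equation}
where $Y$ has a Schwartz density $v$ with respect to Lebesgue measure on $\g$. This is the only limit theorem that we use.

\subsection{The local limit theorems}

Let $\wt H$ be the closed subgroup of $G\times\Z$ generated by $\supp\mu\times\{1\}$, and let $H=\wt H\cap G$. Any $a\in\supp\mu$ normalizes $H$, and $S_N\in a^NH$. We have $H=G$ exactly when $\mu_{ab}$ is non-lattice \cite[\S2.1.4]{BB2}. In all cases $H$ is cocompact (Proposition \ref{cheap}). Let $m$ be the Haar measure of $H$ giving it covolume $1$, and $m_N$ its translate to $a^NH$. The expected approximation to $\mu^{*N}$ is
\[
\nu_N=v_N\,m_N,\qquad v_N(x)=N^{-d/2}\,v\big(D_{1/\sqrt N}(xe^{-NX})\big).
\]
Call $\mu$ \emph{spread out} if some $\mu^{*n}$ is not singular with respect to $m_n$. This is automatic when $H$ is discrete.

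\begin{definition}
The Carnot algebra $\gr\g=\bigoplus_j\g_j/\g_{j+1}$ has the same abelianization as $\g$. Let $d^{\gr}$ be its homogeneous dimension for the same drift. The \emph{defect} is $\Delta=d-d^{\gr}$.
\end{definition}

We have $0\le\Delta<d$. The defect vanishes if $\mu$ is centered, if $G$ is Carnot (for instance free nilpotent or a full unitriangular group), or if $s\le3$; see Lemma \ref{defect}. Write $f_{g,h}(x)=f(gxh)$.

\begin{theorem}[Uniform LLT]\label{main}
Let $f\in C_c(G)$ and $0<\eps_0<1/(2s)$. Consider the estimate
\begin{equation}\label{llt}
\mu^{*N}(f_{g,h})=\nu_N(f_{g,h})+o(N^{-d/2}).
\end{equation}
\begin{enumerate}
\item[(i)] If $\Delta=0$, or if $\mu$ is spread out, then \eqref{llt} holds uniformly in $g,h\in G$.
\item[(ii)] If $\mu$ has a moment of order $1+\Delta/2$, then \eqref{llt} holds uniformly over the pairs with $\min(|g|,|h|)\le N^{1+\eps_0}$.
\item[(iii)] With no extra assumption, the conclusion of (ii) holds for $\mu_N^{*N}$ in place of $\mu^{*N}$, where $\mu_N$ is the restriction of $\mu$ to $\{|x|\le N\}$.
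\end{enumerate}
\end{theorem}

Part (ii) contains \cite[Theorem 1.2]{BB2}, where the moderate translations essentially have size $N^{1/2+\eps}$ transversally to the drift. It needs only a second moment when $\Delta\le2$. By (iii), the lower bound in \eqref{llt} for $f\ge0$ never needs more. Two consequences are immediate.

\begin{corollary}[Lattice LLT]
If $H$ is discrete, then
\[
\sup_{x\in a^NH}\big|\PP(S_N=x)-\operatorname{vol}(G/H)\,v_N(x)\big|=o(N^{-d/2}).
\]
\end{corollary}

By Malcev's embedding theorem, this covers all non-degenerate walks with a second moment on finitely generated torsion-free nilpotent groups, centered or not.

\begin{corollary}[Recentering]
Assume (i) or (ii), and let $y\in G$. Choose bounded $\omega_N$ such that $g_N=\omega_N(D_{\sqrt N}y)e^{NX}$ lies in $a^NH$. Then $N^{d/2}\mu^{*N}*\delta_{g_N^{-1}}\to v(y)\,m$ vaguely.
\end{corollary}

For arbitrary translates we have the following bound.

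\begin{theorem}[Concentration]\label{conc}
For every compact $K\subset G$,
\[
\sup_{g,h\in G}\mu^{*N}(gKh)\ll N^{-(d-\Delta)/2}.
\]
\end{theorem}

\subsection{Failure of the local limit theorem}

The main term in \eqref{llt} is $O(N^{-d/2})$ uniformly in $g,h$, by \eqref{haar} below. Each part of the next theorem therefore contradicts a version of \eqref{llt}. We write $B$ for the open unit ball of $\g$.

\begin{theorem}[Counterexamples]\label{counter}
Let $\Delta\ge1$ be an integer. There are groups $G$ and non-lattice measures $\mu$ of defect $\Delta$ of each of the following kinds.
\begin{enumerate}
\item[(a)] Given $\eps>0$, the measure is finitely supported, and for infinitely many $N$ there are $g,h$ with $|g|,|h|\le N^{1+\eps}$ and $\PP(gS_Nh\in B)>N^{-(d-\Delta)/2-\eps}$.
\item[(b)] The measure is finitely supported, $G$ has step $4$, and for infinitely many $N$ we have $\sup_{g,h}\PP(gS_Nh\in B)>N^{-d/2+1/13}$.
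\item[(c)] Given $2\le p<\Delta/2$, the measure has a moment of order $p$, and
\[
\limsup_N N^{d/2}\sup_h\PP(S_Nh\in B)=\infty .
\]
\item[(d)] Given $2\le p<\Delta/4$, the measure has a moment of order $p$, and
\[
\limsup_N N^{d/2}\,\PP(S_Ne^{-NX}\in B)=\infty .
\]
\end{enumerate}
\end{theorem}

Thus the question in \cite{BB2} on two-sided uniformity has a positive answer in step at most $3$ and a negative one in step $4$. By (a), the exponent in Theorem \ref{conc} is optimal, and no fixed $\eps_0>0$ works for all groups in Theorem \ref{main}(ii). By (d), no moment condition independent of the group implies even the plain LLT.

One gap remains. For $\Delta\ge3$, the least moment order that gives (ii) for all walks of defect $\Delta$ lies between $\Delta/2$ and $1+\Delta/2$, and we do not determine it exactly. Also, our method gives no rate of convergence, so the effective estimates of \cite{Ho} and \cite[Theorem 1.3]{BB2} are not superseded.

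\subsection{Historical remarks}

Alexopoulos \cite{Al1,Al2} proved LLTs for centered measures that are finitely supported on a discrete group or have a continuous compactly supported density. His results for biased measures come from exponential tilting, and do not describe the bulk of $\mu^{*N}$. See \cite{Du} for related $L^2$ estimates, \cite{CR} for concentration functions of spread-out measures, and \cite{BTZ} for recent displacement estimates based on the weight filtration. The proofs in \cite{DH,Ho,BB2} use characteristic functions and path swapping.

We follow a different and older plan, which is to deduce the LLT from the central limit theorem and a regularity estimate. It is used in \cite{BH,CH}, and in \cite{CKSWZ} for symmetric long-range walks on discrete nilpotent groups. Our $L^2$ decay is a variant of the pseudo-Poincar\'e and Nash method \cite{VSC}, for which weighted commutators were used in \cite{SZ}. The weight filtration, the bias extension and the idea of proving a truncated LLT first come from \cite{BB1,BB2}.

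\subsection{The principle behind the proof}

The trajectory $t\mapsto\mu^{*t}*\phi$ is a vector in a unitary representation of $G\times\Z$, and $(S_k,k)$ moves it by $O(\sqrt k)$ on average. Displacement is subadditive. Applying \eqref{clt} at every scale, we find that the elements of displacement $O(r)$ are finely spread through the ball of radius $r$ in $H$. An average over them, with $r$ a small multiple of $\sqrt N$, can be inserted in the middle of $\mu^{*N}$ at little cost. This average acts like a smooth bump, so \eqref{clt} applies.

Large translations require care, because conjugation amplifies rounding errors. Commutator errors can be absorbed only along the lower central series, while sizes are measured by the weight filtration. The defect measures the mismatch between the two.

\subsection{Organization of the paper}

Section \ref{s:prelim} collects the algebraic preliminaries. Theorems \ref{main} and \ref{conc} are proved in Section \ref{s:llt}, and Theorem \ref{counter} in Section \ref{s:counter}.

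\section{Notation and preliminaries}\label{s:prelim}

Implied constants may depend on $G$, $\mu$ and fixed data such as a test function or a compact set. They never depend on times, scales, translations, or the length functions of Section \ref{s:llt}.

\subsection{Filtrations}

Let $\wt G=G\times\R$ and $\chi=(X,1)\in\wt\g$. Giving $\chi$ weight $2$ extends the weight filtration and the dilations to $\wt\g=\g\oplus\R\chi$. The variable $\wt S_n=(S_n,n)$ equals $S_ne^{-nX}e^{n\chi}$.

The \emph{weight} of a Lie monomial in elements of $\g$ is its length plus the number of entries equal to $X$. For $j\ge2$, let $\g_j^{(b)}$ be the span of the monomials of length at least $j$ and weight at least $b$, and put $\g_1^{(b)}=\g^{(b)}$. Then $\g_j^{(b)}=\g_j$ for $b\le j$, and $\g_2^{(b)}=\g^{(b)}$ for $b\ge2$ by \cite[Lemma 2.1]{BB2}. The Jacobi identity gives
\begin{equation}\label{filt}
\g_{j+1}^{(b)}=[\g,\g_j^{(b-1)}]+[\chi,\g_j^{(b-2)}],\qquad
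[\wt\g^{(i)},\g_j^{(b)}]\subset\g_{j+1}^{(b+i)}\subset\g_j^{(b+i)}.
\end{equation}
A non-zero monomial of length $l\ge2$ has weight at most $2l-1$. Hence, for $j\ge2$,
\begin{equation}\label{deep}
\g_j^{(b)}=\g^{(b)}\qquad\text{if } b\ge2j-2.
\end{equation}
Set $\delta_j=\sum_{b\ge1}\dim\big((\g_j^{(b)}+\g_{j+1})/\g_{j+1}\big)$.

\begin{lemma}\label{defect}
We have $\sum_j\delta_j=d-\Delta$ and $\Delta\ge0$. Moreover $\Delta=0$ if and only if $\g_j^{(b)}=\g_j\cap\g^{(b)}$ for all $j,b$. This holds if $X=0$, if $\g$ is Carnot, or if $s\le3$.
\end{lemma}

\begin{proof}
The $b$-th term of the weight filtration of $\gr\g$ is $\bigoplus_j(\g_j^{(b)}+\g_{j+1})/\g_{j+1}$, so $d^{\gr}=\sum\delta_j$. Replacing $\g_j^{(b)}$ by the larger space $\g_j\cap\g^{(b)}$ in this sum gives $d$. Equality means that $\g_j\cap\g^{(b)}=\g_j^{(b)}+\g_{j+1}\cap\g^{(b)}$ for all $j,b$, and the criterion follows by descending induction on $j$. The centered and Carnot cases are clear. If $j\le3$, then $b\le j$ or $b\ge2j-2$, so \eqref{deep} settles the last case.
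\end{proof}

\subsection{Gauges}\label{s:gauge}

Choose complements and norms for each filtration $(\g_j^{(b)})_b$. This defines dilations $D^j_r$ and a gauge $|\cdot|_j\ge1$ on $G_j$, with $D^1_r=D_r$ and $|\cdot|_1=|\cdot|$. The same construction applies to $\wt G$. Following Guivarc'h \cite{Gu}, we scale the norms so that
\[
|xy|_j\le|x|_j+|y|_j .
\]
This is possible because $(xy)^{(b)}-x^{(b)}-y^{(b)}$ involves only components of weight less than $b$, and has norm at most $C_b\sum_{0<i<b}|x|_j^i|y|_j^{b-i}$. We scale the $b$-th norm, inductively, so that $C_b\le1$.

For $R\ge1$, we have $|z|_j\ll R$ if and only if $z=\sum z_b$ with $z_b\in\g_j^{(b)}$ and $\|z_b\|\ll R^b$. So a bounded family of linear maps respecting filtrations increases gauges by a bounded factor at most. This applies to the inclusion $G_{j+1}\subset G_j$ and to conjugation by bounded elements.

As $r\to\infty$, the rescaled product $D^j_{1/r}(D^j_rx\cdot D^j_ry)$ converges locally uniformly to a nilpotent group law $*'$, for which the dilations are automorphisms. The same holds on $\wt G$, where \eqref{clt} reads
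\begin{equation}\label{clt2}
D_{1/\sqrt n}\wt S_n\longrightarrow Y*'\chi\quad\text{in law}.
\end{equation}

For $2\le j\le s$, let $\kr_j=\g_j$ if $\Delta=0$, and $\kr_j=\g^{(2j-2)}$ otherwise. These are decreasing ideals with $\kr_j\subset\g_j$. The corresponding normal subgroups $R_j$ satisfy $xR_j=x+\kr_j$. For $c\in G_j$, put $[c]_j=\inf_{y\in R_j}|cy|_j$.

\begin{lemma}\label{quot}
\begin{enumerate}
\item[(a)] There is a linear projection $\pr_j$ of $\g$ with kernel $\kr_j$ such that $|x^{-1}\pr_j(x)|_j\ll|x|$.
\item[(b)] If $c\in G_j$, $2\le i\le j$, and $\omega$ is bounded, then $[\omega c\omega^{-1}]_i\ll[c]_j$.
\item[(c)] If $1\le j<s$, $\eta\in G_j$ is bounded and $h\in G$, then
\[
[\eta h\eta^{-1}h^{-1}]_{j+1}\ll|h|^{(j-1)/(2j-1)}.
\]
The left side equals $1$ if $\Delta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{defect} or \eqref{deep}, $\kr_j\cap\g^{(b)}\subset\g_j^{(b)}$ for all $b$. Choose $\pr_j$ preserving each $\g^{(b)}$. Then $|\pr_jx|\ll|x|$, and $\mathrm{id}-\pr_j$ maps $\g^{(b)}$ into $\g_j^{(b)}$. The latter gives $|y|_j\ll|y|$ on $R_j$, and (a) follows. Part (b) is clear.

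For (c), expand the commutator into Lie monomials in $\eta$ and the components $h^{(i)}$. Each monomial contains both. If its $h$-entries have total weight $w\ge1$, it has norm $O(|h|^w)$ and lies in $\g_{j+1}^{(j+w)}$ by \eqref{filt}. For $w\ge j$ it lies in $\kr_{j+1}$. For $w<j$ we have $w/(j+w)\le(j-1)/(2j-1)$.
\end{proof}

\subsection{Oscillation of polynomials}

The next lemma plays the role of the sublevel estimate used in \cite{Ho}.

\begin{lemma}\label{poly}
Let $K\subset H$ be compact and $\varphi\in C_c(\R)$. As a neighborhood $W$ of $1$ in $H$ shrinks to $1$, the integral $\int_K\osc_{yW}(\varphi\circ P)\,dm(y)$ tends to $0$, uniformly over real polynomials $P$ on $\g$ of bounded degree.
\end{lemma}

\begin{proof}
The identity component $H^\circ$ is open in $H$ and is a linear subspace of $\g$. The set $K$ meets finitely many of its cosets, so after translating we may assume $H=H^\circ$. Consider sequences $W_i$ and $P_i$. If the restrictions $P_i|_H$ are bounded, they are equicontinuous on compact sets and we are done. Otherwise, along a subsequence, they tend to infinity in norm and their normalizations converge to some $P\ne0$. Then $\varphi\circ P_i$ eventually vanishes near each point outside the null set $\{P=0\}$. Dominated convergence concludes.
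\end{proof}

\section{Uniform local limit theorem}\label{s:llt}

A \emph{length} is a continuous function $\ell:\wt H\to[0,\infty)$ with $\ell(1)=0$, $\ell(x^{-1})=\ell(x)$ and $\ell(xy)\le\ell(x)+\ell(y)$. It is \emph{admissible} if
\[
\E\,\ell(\wt S_n)\le\sqrt n\qquad\text{for all }n\ge1.
\]
We first show that an admissible length is small on many elements, and build smoothing measures from them. We then apply this to a length coming from the regular representation.

\subsection{Elements of small length}

Put $H_1=H$, and let $H_{j+1}$ be the closure of $[\wt H,H_j]$. These are decreasing normal subgroups of $\wt H$, with $H_j\subset G_j$.

\begin{proposition}\label{cheap}
Let $\ell$ be admissible and $1\le j\le s$. All constants below are independent of $\ell$.
\begin{enumerate}
\item[(a)] Every $z\in G_j$ can be written $z=wz'$ with $w\in H_j$, $\ell(w)\ll|z|_j$ and $|z'|_j\ll1$. In particular $H_j$ is cocompact in $G_j$.
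\item[(b)] There is $C$, and for each neighborhood $U$ of $1$ there is $C_U$, such that for every $z\in H_j$ some $\eta\in U\cap H_j$ satisfies $\ell(z\eta)<C|z|_j+C_U$.
\item[(c)] If $\mu$ is spread out, then $\ell(z)\ll|z|$ for all $z\in H$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\mathcal A_j$ be the set of $x\in\g_j$ with the following property. For every neighborhood $O$ of $x$ there are $C,r_0$ such that, for all $r\ge r_0$ and all admissible $\ell$, some $w\in H_j$ satisfies $D^j_{1/r}w\in O$ and $\ell(w)\le Cr$. Define $\wt{\mathcal A}\subset\wt\g$ in the same way, using $\wt H$. Each of these sets is a closed subgroup for $*'$ and is invariant under dilations. It is therefore connected, and so is a linear subspace.

Let $y\in\supp Y$ and $n=\lfloor r^2\rfloor$. By \eqref{clt2}, $D_{1/r}\wt S_n$ lies in a given neighborhood of $y*'\chi$ with probability bounded below. Markov's inequality gives $y*'\chi\in\wt{\mathcal A}$. The quotient of two possible values of $\wt S_n$ lies in $H$, so $y*'y'^{-1}\in\mathcal A_1$ for $y,y'\in\supp Y$. Since $\supp Y$ has interior, $\mathcal A_1=\g$, and then $\wt{\mathcal A}=\wt\g$.

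Suppose that $\mathcal A_j=\g_j$. For $x\in\wt\g$ and $z\in\g_j$, apply $D^{j+1}_{1/r}$ to the group commutator of $D_rx$ and $D^j_rz$. By \eqref{filt}, the result converges locally uniformly to a polynomial map $c(x,z)$. A commutator has length at most twice the sum of the lengths, so $c$ takes values in $\mathcal A_{j+1}$. The bilinear part of $c$ then does too. For $x,z$ homogeneous of weights $i,b$, this part is the component of weight $i+b$ of $[x,z]$ in $\g_{j+1}$. These components span $\g_{j+1}$ by \eqref{filt}. Thus $\mathcal A_j=\g_j$ for all $j$.

Cover the compact set $\{|x|_j=1\}$ by finitely many small open sets $O$. We obtain $C,r_0$ such that, whenever $r=|z|_j\ge r_0$, some $w\in H_j$ has $\ell(w)\le Cr$ and $|w^{-1}z|_j\le r/2$. Iterating and summing the geometric series proves (a). Cocompactness follows by taking $\ell=0$.

(b) Let $\mathcal C_j$ be the set of $z\in H_j$ such that $\sup_\ell\inf_{O\cap H_j}\ell<\infty$ for every neighborhood $O$ of $z$. Define $\wt{\mathcal C}\subset\wt H$ likewise. These are closed subgroups. By Markov's inequality $\wt{\mathcal C}$ contains $\supp\mu\times\{1\}$, so it equals $\wt H$. As $H$ is open in $\wt H$, we get $\mathcal C_1=H_1$. Taking commutators gives $\mathcal C_j=H_j$ for all $j$. If $z\in H_j$, the element $z'$ in (a) lies in a fixed compact subset of $H_j$. Cover this subset by finitely many open sets $O$ with $O^{-1}O\subset U$ to obtain (b).

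(c) The law of some $\wt S_n$ dominates a positive multiple of Haar measure on a compact set $E\subset\wt H$ of positive measure. Hence $\int_E\ell\ll1$. For $\eta$ in a small neighborhood $U$ of $1$ in $H$, the set $E\cap E\eta^{-1}$ has at least half the measure of $E$. Averaging $\ell(\eta)\le\ell(x)+\ell(x\eta)$ over this set gives $\ell\ll1$ on $U$. Now apply (b).
\end{proof}

The groups $\wt H$ and $H$ are nilpotent, hence unimodular. Writing each translation as a bounded element times an element of $H$, we get
\begin{equation}\label{haar}
\sup_{N\ge0}\ \sup_{g,h\in G}m_N(gKh)<\infty\qquad\text{for every compact }K.
\end{equation}

\subsection{Smoothing measures}

Let $\rho$ be the multiple of $\max(0,1-\|x\|^2)$ with integral $1$, and put $\rho_r=r^{-d}\rho\circ D_{1/r}$. For bounded $\omega$, both $\rho_r(\omega x)$ and $\rho_r(x\omega)$ equal $\rho_r(x)+o(r^{-d})$ uniformly, and they vanish unless $|x|\ll r$. Integrating over a bounded fundamental domain of $H$ gives $m(\rho_r)\to1$.

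\emph{Case (i)} will refer to the hypothesis of Theorem \ref{main}(i). In that case every $h\in G$ is called \emph{$r$-moderate}. Otherwise $h$ is $r$-moderate if $|h|\le r^{2+1/s}$.

\begin{proposition}\label{smooth}
For every admissible $\ell$ and every large $r$, there are probability measures $\alpha,\beta$ on $H$ with $\int\ell\,d\alpha+\int\ell\,d\beta\ll r$ and the following properties.
\begin{enumerate}
\item[(a)] For every compact $K$ and all $g,h\in G$, we have $\alpha(gKh)\ll r^{-(d-\Delta)}$.
\item[(b)] For every $f\in C_c(G)$, we have $\beta(f_{g,h})=(\rho_rm)(f_{g,h})+o(r^{-d})$ as $r\to\infty$, uniformly in $\ell$, in $g\in G$, and in $r$-moderate $h$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The image of $\{|z|_j\le r\}$ in $G_j/G_{j+1}$ contains a box of volume $\gg r^{\delta_j}$ with sides $\gg r$. Apply Proposition \ref{cheap}(a) to lifts of a sufficiently coarse grid in this box. We get a set $W_j\subset H_j$ of $\gg r^{\delta_j}$ elements of length $O(r)$ that are $1$-separated modulo $G_{j+1}$. Let $\alpha$ be the law of $w_1\cdots w_s$, with independent uniform $w_j\in W_j$.

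Modulo $G_{j+1}$, the element $w_j$ is central. So once $w_1,\dots,w_{j-1}$ are given, the condition $w_1\cdots w_s\in gKh$ confines $w_j$ to a translate of a bounded set in $G_j/G_{j+1}$. This leaves $O(1)$ choices. We conclude by Lemma \ref{defect}.

(b) If $\mu$ is spread out, take $\beta=\rho_rm/m(\rho_r)$ and use Proposition \ref{cheap}(c) and \eqref{haar}. Otherwise we round each $x\in H$ at random to a nearby element of small length.

\smallskip
\emph{Step 1: approximating $x$ modulo $H_{j+1}$.} For $1\le j<s$, take independent $\xi_j\in G_{j+1}$ with density proportional to $e^{-|\xi|_{j+1}/r}$. This is the device known as the Laplace mechanism \cite{DMNS}. We have $\E|\xi_j|_{j+1}\ll r$. By subadditivity, for $c\in G_{j+1}$ the law of $c\xi_j$ is at most $e^{|c|_{j+1}/r}$ times the law of $\xi_j$.

Fix a Borel choice $\bar x$ of representative of $xH_{j+1}$. By cocompactness, fix a Borel map $\lfloor\cdot\rfloor:G_{j+1}\to H_{j+1}$ with $y^{-1}\lfloor y\rfloor$ bounded. Define
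\[
x_j=\bar x\,\big\lfloor\bar x^{-1}\pr_{j+1}(x\xi_j)\big\rfloor\in xH_{j+1},\qquad x_0=1,\qquad x_s=x.
\]
Lemma \ref{quot}(a) gives $|x^{-1}x_j|_{j+1}\ll|x|+|\xi_j|_{j+1}$ for $1\le j<s$. So the elements $z_j=x_{j-1}^{-1}x_j\in H_j$ satisfy
\begin{equation}\label{digits}
\E|z_j|_j\ll|x|+r\qquad(1\le j\le s).
\end{equation}
Replacing $x$ by $xc$ with $c\in H_{j+1}$ does not change $\bar x$. Since $\pr_{j+1}$ is constant on cosets of the normal subgroup $R_{j+1}$, it changes the law of $x_j$ by a factor at most $e^{[c]_{j+1}/r}$. By independence and Lemma \ref{quot}(b), it changes the law of $(x_1,\dots,x_j)$ by a factor at most $e^{O([c]_{j+1}/r)}$.

\smallskip
\emph{Step 2: rounding.} Let $U$ be a bounded open neighborhood of $1$, which shrinks to $1$ as $r\to\infty$ so slowly that $C_U\le r$. Put $\theta_0=1$. Inductively, let $\eta_j$ be the first element of a fixed dense sequence in $U\cap H_j$ such that
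\[
\ell\big(\theta_{j-1}^{-1}z_j\theta_{j-1}\,\eta_j\big)<C|\theta_{j-1}^{-1}z_j\theta_{j-1}|_j+C_U,
\]
and put $\theta_j=\theta_{j-1}\eta_j$. Such an element exists by Proposition \ref{cheap}(b) and continuity. The argument of $\ell$ is $(x_{j-1}\theta_{j-1})^{-1}x_j\theta_j$, so \eqref{digits} gives $\E\,\ell(x\theta_s)\ll|x|+r$. Let $\beta$ be the law of $x\theta_s$ when $x$ has law $\rho_rm/m(\rho_r)$. Then $\int\ell\,d\beta\ll r$.

The tuple $\underline\eta=(\eta_1,\dots,\eta_j)$ is a Borel function of $(x_1,\dots,x_j)$ with countably many values. Write $k_j(x,\underline\eta)$ for the probability of the value $\underline\eta$. For $j<s$, Step 1 gives
\begin{equation}\label{private}
k_j(xc,\underline\eta)=e^{O([c]_{j+1}/r)}\,k_j(x,\underline\eta)\qquad(c\in H_{j+1}).
\end{equation}

\smallskip
\emph{Step 3: the distribution of $\beta$.} We may assume $f\ge0$. By cocompactness we may also assume $g,h\in H$, if we let $f$ range over an equicontinuous bounded family with supports in a fixed compact set. This changes $|h|$ by $O(1)$. For $0\le F\in C_c(H)$ put
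\[
I_j(F)=\int_H\E\,F(gx\theta_jh)\,dm(x)=\sum_{\underline\eta}\int_HF(gx\theta_jh)\,k_j(x,\underline\eta)\,dm(x).
\]
For each $\underline\eta$ we have
\[
\theta_jh=c\,\theta_{j-1}h\,\eta_j,\qquad c=\theta_{j-1}(\eta_jh\eta_j^{-1}h^{-1})\theta_{j-1}^{-1}\in H_{j+1}.
\]
If $j=s$, then $c=1$. If $j<s$, then $[c]_{j+1}=o(r)$ by Lemma \ref{quot}, because $(2+1/s)(j-1)<2j-1$. Substitute $xc^{-1}$ for $x$ in each integral and use \eqref{private}. This gives
\[
I_j(F)=e^{o(1)}\int_H\E\,F(gx\theta_{j-1}h\eta_j)\,dm(x).
\]
Bound the integrand by taking the supremum or infimum over $\eta_j\in U\cap H$, and iterate down to $I_0=m$. With $W=(U\cap H)^s$, we obtain
\begin{equation}\label{sandwich}
e^{-o(1)}\int_H\inf_{yW}F\,dm(y)\le I_s(F)\le e^{o(1)}\int_H\sup_{yW}F\,dm(y).
\end{equation}
In particular $I_s(f)\ll1$. Since $\rho_r(x)=\rho_r(x\theta_s)+o(r^{-d})$, it follows that
\[
m(\rho_r)\,\beta(f_{g,h})=r^{-d}\big(I_s(F)+o(1)\big),\qquad F(y)=f(y)\,\rho\big(D_{1/r}(g^{-1}yh^{-1})\big).
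\]
The second factor of $F$ has the form $\varphi\circ P$ of Lemma \ref{poly}. That lemma and \eqref{sandwich} give $I_s(F)=m(F)+o(1)$. Finally $r^{-d}m(F)=(\rho_rm)(f_{g,h})$.
\end{proof}

\subsection{Almost invariance and decay in $L^2$}

Let $\pi$ be the left regular representation on real $L^2(G)$, and write $\pi(\sigma)=\int\pi\,d\sigma$.

\begin{lemma}\label{inv}
Let $\mu'\le\mu$ have mass at least $1-1/n$. Let $u\in L^2(G)$ and $u_t=\pi(\mu')^tu$. There is an admissible $\ell$ such that, for every probability measure $\sigma$ on $H$, some integer $0\le t<n$ satisfies
\[
\|\pi(\sigma)u_t-u_t\|\le2n^{-1/2}\|u\|\int\ell\,d\sigma .
\]
\end{lemma}

\begin{proof}
Assume $u\ne0$. The group $G\times\Z$ acts isometrically on square-summable maps $\mathcal U:\Z\to L^2(G)$ by $((x,k)\mathcal U)(t)=\pi(x)\mathcal U(t-k)$. Take $\mathcal U(t)=u_t$ for $0\le t<n$, and $\mathcal U(t)=0$ otherwise. Then
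\[
\int\langle(x,k)\mathcal U,\mathcal U\rangle\,d\mu'^{*k}(x)=\sum_{k\le t<n}\|u_t\|^2\ge\|\mathcal U\|^2-k\|u\|^2 .
\]
Replacing $\mu'$ by $\mu$ changes the left side by at most $(k/n)\|\mathcal U\|^2\le k\|u\|^2$. Hence $\E\|\wt S_k\mathcal U-\mathcal U\|^2\le4k\|u\|^2$, and $\ell(w)=\|w\mathcal U-\mathcal U\|/(2\|u\|)$ is admissible. By Minkowski's inequality,
\[
\sum_{0\le t<n}\|\pi(\sigma)u_t-u_t\|^2\le\Big(2\|u\|\int\ell\,d\sigma\Big)^2 .\qedhere
\]
\end{proof}

We record two facts about the truncation $\mu_N$. Its mass is $1-o(N^{-2})$. Also $\int e^{|x|/N}d\mu_N\le1+O(1/N)$, so subadditivity gives
\begin{equation}\label{tail}
\mu_N^{*t}(|x|>RN)\ll e^{-R}\qquad(t\le2N).
\end{equation}

\begin{proposition}\label{decay}
Let $\phi\in C_c(G)$.
\begin{enumerate}
\item[(a)] Uniformly in $h\in G$, we have $\|\pi(\mu)^n\pi(h)\phi\|\ll n^{-(d-\Delta)/4}$. In case (i) the bound improves to $n^{-d/4}$.
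\item[(b)] Let $0<\eps_1<1/(2s)$. If $n\ge N/4$ and $|h|\le N^{1+\eps_1}$, then $\|\pi(\mu_N)^n\pi(h)\phi\|\ll N^{-d/4}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu'$ be $\mu$ or $\mu_N$; in the second case restrict to $n\le N$, with $N$ large. The numbers $A_n=\|\pi(\mu')^n\pi(h)\phi\|$ are non-increasing. Fix a small $\tau>0$ and put $r=\tau\sqrt n$, with $n$ large. Apply Lemma \ref{inv} to $u=\pi(\mu')^n\pi(h)\phi$, taking for $\sigma$ one of the measures of Proposition \ref{smooth}. For some $t<n$, and with $C$ independent of $\tau$,
\[
A_{2n}\le\|u_t\|\le C\tau A_n+\|\pi(\sigma)u_t\|.
\]
Put $K=(\supp\phi)^{-1}$. The inequality $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$ gives
\begin{equation}\label{sup}
\|\pi(\sigma)u_t\|^2\ll\sup_{y\in G}\int\sigma\big(yK(xh)^{-1}\big)\,d\mu'^{*(n+t)}(x).
\end{equation}

(a) With $\sigma=\alpha$, we get $A_{2n}\le C\tau A_n+O_\tau(n^{-(d-\Delta)/4})$. Choose $\tau$ with $2^{d/4}C\tau\le1/2$ and iterate. In case (i), take $\sigma=\beta$ instead. Then \eqref{sup} is $O(r^{-d})$ by Proposition \ref{smooth}(b) and \eqref{haar}.

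(b) Choose $0<c<1$ with $(1-c)(1+\frac1{2s})>1+\eps_1$. For $N^{1-c}\le n\le N$ and $N$ large, we have $r^{2+1/s}\ge2N^{1+\eps_1}$. By \eqref{tail}, $xh$ is then $r$-moderate outside a set of measure $O(e^{-N^{\eps_1}})$. Taking $\sigma=\beta$, we find that $A'_n=n^{d/4}A_n$ satisfies
\[
A'_{2n}\le2^{d/4}C\tau A'_n+O_\tau(1)
\]
in this range. Choose $\tau$ with $2^{d/4}C\tau\le2^{-d/c}$. Start at $n=\lceil N^{1-c}\rceil$, where $A'_n\ll N^{d/4}$. After $c\log_2N-O(1)$ doublings we reach some $n\in(N/8,N/4]$, and there $A'_n\ll1$.
\end{proof}

The reflected measure $\check\mu$ has drift $-X$ and satisfies the same hypotheses as $\mu$, so Proposition \ref{decay} applies to it. Call $f(x)=\langle\pi(x)\phi,\psi\rangle$, with $\phi,\psi\in C_c(G)$, a \emph{coefficient}. For such $f$ and any finite measures $\sigma_1,\sigma_2$,
\begin{equation}\label{coef}
(\sigma_1*\sigma_2)(f_{g,h})=\big\langle\pi(\sigma_2)\pi(h)\phi,\ \pi(\check\sigma_1)\pi(g^{-1})\psi\big\rangle .
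\end{equation}

\begin{proof}[Proof of Theorem \ref{conc}]
Choose a coefficient $f\ge\mathbf 1_K$ and split $\mu^{*N}$ into two halves. Apply \eqref{coef}, Cauchy--Schwarz and Proposition \ref{decay}(a).
\end{proof}

\subsection{The smoothed walk}

\begin{lemma}\label{macro}
Let $r=\tau\sqrt N$ and $N/4\le t\le3N/4$. The measure $\mu^{*(N-t)}*(\rho_rm)*\mu^{*t}$ has a density $q$ with respect to $m_N$, and
\[
\lim_{\tau\to0}\ \limsup_{N\to\infty}\ \sup_{t,x}\ N^{d/2}|q(x)-v_N(x)|=0 .
\]
\end{lemma}

\begin{proof}
Let $S'$ be an independent copy of the walk. By unimodularity of $\wt H$, we have $q(x)=\E\,\rho_r(S_{N-t}^{-1}\,x\,S_t'^{-1})$. Fix $\tau$ and consider any sequence of triples $(N,t,x)$ with $N\to\infty$. Passing to a subsequence, assume that $t/N\to\lambda$, and that $D_{1/\sqrt N}(xe^{-NX})$ tends to some $\xi\in\g$ or to infinity. In the latter case $N^{d/2}q(x)$ and $N^{d/2}v_N(x)$ both tend to $0$, the first by tightness.

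In the former case, write all limiting products in $(\wt\g,*')$. By \eqref{clt2}, the pair $(\wt S_{N-t},\wt S'_t)$ rescaled by $D_{1/\sqrt N}$ converges in law to a pair $(Z,Z')$ of independent variables. Here $Z'=Y_\lambda e^{\lambda\chi}$, where $Y_\lambda$ has the law of $D_{\sqrt\lambda}Y$. Let $v^\lambda$ be the density of $Y_\lambda$, and put $V=Z^{-1}\xi\,e^{(1-\lambda)\chi}\in\g$. Then
\[
N^{d/2}q(x)\longrightarrow\E\,\rho_\tau(VY_\lambda^{-1})=\E\int\rho_\tau(y)\,v^\lambda(y^{-1}V)\,dy .
\]
By \eqref{clt2} at time $N$, the product $ZZ'$ has the law of $Ye^\chi$. Comparing continuous densities gives $v(\xi)=\E\,v^\lambda(V)$. So the limits of $N^{d/2}q(x)$ and $N^{d/2}v_N(x)$ differ by at most
\[
\sup\big\{|v^\lambda(y^{-1}z)-v^\lambda(z)|:\ y\in\supp\rho_\tau,\ z\in\g,\ \tfrac14\le\lambda\le\tfrac34\big\}.
\]
This tends to $0$ with $\tau$, since $v$ is continuous and vanishes at infinity.
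\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
We treat (i) and (iii) together, with $\mu'=\mu$ and $\mu'=\mu_N$ respectively. For (iii), fix $\eps_0<\eps_1<1/(2s)$ and assume at first that $|g|,|h|\le N^{1+\eps_1}$.

Let $f$ be a coefficient. Put $n=\lfloor N/3\rfloor$ and $r=\tau\sqrt N$. Apply Lemma \ref{inv} to $u=\pi(\mu')^n\pi(h)\phi$, and let $\beta$ be the measure that Proposition \ref{smooth} attaches to the resulting length. By \eqref{coef} and Proposition \ref{decay}, there is $t\in[n,2n)$ such that
\[
\mu'^{*N}(f_{g,h})=\big(\mu'^{*(N-t)}*\beta*\mu'^{*t}\big)(f_{g,h})+O(\tau N^{-d/2}),
\]
with a constant independent of $\tau$. The main term is an average of $\beta(f_{gy,\,y'h})$, where $y'$ is distributed according to $\mu'^{*t}$. In case (i), $y'h$ is always $r$-moderate. In case (iii) it is $r$-moderate outside a set of measure $O(e^{-N^{\eps_1}})$, by \eqref{tail}. So Proposition \ref{smooth}(b) lets us replace $\beta$ by $\rho_rm$, with error $o_\tau(N^{-d/2})$.

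Next we replace $\mu'$ by $\mu$. By \eqref{haar}, this costs $O(N\mu(|x|>N)\,r^{-d})=o_\tau(N^{-d/2})$. Now apply Lemma \ref{macro} and \eqref{haar}, and let $N\to\infty$ and then $\tau\to0$. This proves the estimate for coefficients.

In particular $\mu'^{*N}(g^{-1}Kh^{-1})\ll N^{-d/2}$ in the range considered. Every $f\in C_c(G)$ is a uniform limit of coefficients with supports in a fixed compact set: take $\psi=f$ and let $\phi$ be an approximate identity. The estimate therefore extends to all $f$. This proves (i).

For (iii), it remains to treat the pairs where one of $|g|,|h|$ is at most $N^{1+\eps_0}$ and the other exceeds $N^{1+\eps_1}$. For large $N$, we then have $|x|\ge N^{1+\eps_1}/2$ on the support of $f_{g,h}$. So $\mu_N^{*N}(f_{g,h})$ is negligible by \eqref{tail}. The term $\nu_N(f_{g,h})$ is $o(N^{-d/2})$ by \eqref{haar}, because $|xe^{-NX}|\ge N$ on this support and $v$ vanishes at infinity.

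Finally we prove (ii). We have
\[
0\le\mu^{*N}-\mu_N^{*N}\le\sum_{i=1}^N\mu^{*(i-1)}*(\mu-\mu_N)*\mu^{*(N-i)} .
\]
In each term, apply Theorem \ref{conc} to the longer convolution power. This yields
\[
\sup_{g,h}\big|(\mu^{*N}-\mu_N^{*N})(f_{g,h})\big|\ll N\,\mu(|x|>N)\,N^{-(d-\Delta)/2}.
\]
A moment of order $1+\Delta/2$ makes this $o(N^{-d/2})$, so (ii) follows from (iii).
\end{proof}

\section{Counterexamples}\label{s:counter}

We construct groups in which a large translation cancels the leading part of $\Delta$ coordinates of the walk, provided that $\mu$ is very close to a measure on a suitable arithmetic subgroup.

\subsection{The groups}

Fix integers $\Delta\ge1$, $n\ge2$ and $k>2n+1$. Let $E$ be the affine space of pairs $(x,y)$, where $x=(x_0,\dots,x_{k-1})$ and $y=(y_0,\dots,y_{n-1})$ with $y_0=1$. The group $L=\R^k\times U_n$ acts transitively on $E$, by translations on $x$ and by lower unitriangular matrices on $y$. The drift is $X=\partial/\partial x_0$. Give $y_a$ weight and degree $a$. Give each $x_i$ weight and degree $1$, except that $x_0$ has weight $2$.

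Put $q=x_1^n+\dots+x_{k-1}^n$ and $Q=x_0^n+y_{n-1}q$. Let $\mathcal S$ consist of the polynomials
\[
y_a,\quad y_ax_i^b\quad(0\le a<n,\ 0\le i<k,\ 1\le b<n),\qquad y_aq\quad(0\le a<n-1).
\]
The three spaces with bases
\[
\mathcal P:\ \mathcal S\cup\{Q\},\qquad\mathcal P_0:\ \mathcal S\cup\{y_{n-1}q\},\qquad\widehat{\mathcal P}:\ \mathcal S\cup\{y_{n-1}q,\,x_0^n\}
\]
are $L$-invariant. For each such space $\mathcal R$, form the nilpotent group $(\mathcal R^*)^\Delta\rtimes L$, where $(lw)(P)=w(P\circ l)$. Call these groups $G$, $G_0$ and $\widehat G$. Restriction defines a surjection $\widehat G\to G$, which is an isomorphism on abelianizations.

\begin{lemma}\label{group}
The group $G$ has step $2n$ and defect $\Delta$. If $d_L$ is the homogeneous dimension of $L$, then $d-\Delta=d_L+\Delta\sum_P(1+\wgt P)$, where $P$ runs over the above basis of $\mathcal P_0$.
\end{lemma}

\begin{proof}
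The Lie algebra of $L$ is generated by the vector fields $\partial/\partial x_i$ and $y_{a-1}\partial/\partial y_a$. Each lowers weights by $1$, except for $X$, which lowers them by $2$. Only constants are killed by all of them. Hence the $b$-th term of the weight filtration is the sum of that of $L$ and, in each copy of $\mathcal R^*$, the annihilator of the polynomials of weight at most $b-2$. The leading parts of the basis elements are linearly independent. So the homogeneous dimension is $d_L+\Delta\sum(1+\wgt P)$, summed over the basis of $\mathcal R$.

The same description, with degree in place of weight, gives the lower central series. The part of top degree of $Q$ is $y_{n-1}q$, of degree $2n-1$. Thus $G$ has step $2n$ and its associated Carnot group is $G_0$. Finally $\wgt Q=2n$, while $\wgt(y_{n-1}q)=2n-1$.
\end{proof}

\subsection{An arithmetic perturbation}

Put $\kappa=\frac{2n+1}{2n-2}$ and $\gamma=\frac\Delta2\big(1-\frac{2n+1}k\big)$.

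\begin{proposition}\label{perturb}
Let $\mu_0$ be a finitely supported non-degenerate measure on $G$ with drift $X$, and let $\eps>0$. For every $N$, one can move the atoms and weights of $\mu_0$ by at most $\eps$, keeping the drift, so that the new walk satisfies
\[
\PP(gS_Nh\in B)\gg N^{-d/2+\gamma}\qquad\text{for some $g,h$ with }|g|,|h|\ll N^\kappa .
\]
The constants depend on $\mu_0$ and $\eps$, but not on $N$.
\end{proposition}

\begin{proof}
Put $r=\sqrt N$, $M=r^{2n+1}$, $\theta=M^{1/k}$ and $F=q+x_0^n/M\in\widehat{\mathcal P}$.

\smallskip
\emph{The subgroup.} Fix a totally real number field of degree $k$, with ring of integers $\mathcal O$ and embeddings $\iota_0,\dots,\iota_{k-1}$. By Dirichlet's unit theorem, there is a totally positive unit $\zeta$ with $\iota_0\zeta\asymp\theta^{1-k}$ and $\iota_i\zeta\asymp\theta$ for $i\ge1$. Define $c_i>0$ by $c_0^n=M\iota_0\zeta/\theta$ and $c_i^n=\iota_i\zeta/\theta$ for $i\ge1$. Then all $c_i\asymp1$. For an integer $T$, consider the lattice
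\[
\Lambda=\{(c_i\,\iota_i\xi)_i:\ \xi\in T^{-1}\mathcal O\}\subset\R^k .
\]
On $\Lambda$ we have $F=\theta^{-1}\operatorname{Tr}(\zeta\xi^n)\in\theta^{-1}T^{-n}\Z$.

Let $\Gamma_L$ be the product of $\Lambda$ and the group of matrices in $U_n$ whose $a$-th subdiagonal has entries in $T^{-a}\Z$. Let $\mathcal V\subset\widehat{\mathcal P}^*$ be the group generated by the functionals $T^{-1}\mathrm{ev}_z$, where $z$ runs over the $\Gamma_L$-orbit of the point $x=0$, $y=(1,0,\dots,0)$. Put $\Gamma=\mathcal V^\Delta\rtimes\Gamma_L\subset\widehat G$. Every $w\in\mathcal V$ satisfies
\begin{equation}\label{integral}
w(1)\in T^{-1}\Z,\qquad\big(c_i^{-b}w(x_i^b)\big)_i\in T^{-b-1}\iota(\mathcal O),\qquad w(F)\in\theta^{-1}T^{-n-1}\Z .
\end{equation}

Some evaluations form a basis of $\widehat{\mathcal P}^*$, and so do all nearby evaluations. Hence $\Gamma$ becomes dense on compact sets as $T\to\infty$, uniformly in $N$. Lift the atoms of $\mu_0$ to $\widehat G$, fix $T$ large, and move the atoms slightly into $\Gamma$. By non-degeneracy, a small change of the weights restores the drift. Let $\widehat S_N\in\Gamma$ be the resulting walk and $S_N$ its image in $G$.

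\smallskip
\emph{Tightness.} Consider polynomials on the bias extension of $\widehat G$, graded by weight. The one-step operator $P\mapsto\E P(\,\cdot\,\wt S_1)-P$ lowers weights by at least $2$, because the component of weight $1$ of $\wt S_1$ is centered. It is bounded independently of $N$ on polynomials of bounded weight. The binomial formula gives $\E P(\wt S_N)\ll N^b$ when $P$ has weight $2b$. Therefore, with probability at least $1/2$, we have $|\widehat S_Ne^{-NX}|\ll r$. Write $\widehat S_N=(w_1,\dots,w_\Delta,l)$. On this event, each $w=w_i$ and each $P$ in the basis of $\widehat{\mathcal P}$ satisfy
\begin{equation}\label{size}
|le^{-NX}|\ll r,\qquad|w(P)|\ll r^{1+\wgt P}.
\end{equation}

\smallskip
\emph{Counting.} Fix a small constant $\delta>0$. Record $l$, for which there are $O(r^{d_L})$ possibilities. For each $w=w_i$, record the following data, whose possible values we count using \eqref{integral} and \eqref{size}.
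\begin{itemize}
\item The exact values $w(P)$ for $P=1$ and $P=x_i^b$ with $b<n$. There are $O(\prod_Pr^{1+\wgt P})$ possibilities.
\item The exact value $w(F)$. As $|w(F)|\ll r^{n+1}$, there are $O(\theta r^{1+\wgt q})$ possibilities.
\item The value $w(x_0^n)/M$, to within $\delta$. There are $O(1)$ possibilities.
\item The value $w(P)$, to within $\delta$, for each basis element $P$ of $\mathcal P_0$ that involves some $y_a$ with $a\ge1$. There are $O(r^{1+\wgt P})$ possibilities for each.
\end{itemize}
By Lemma \ref{group}, the number of records is $O(r^{d-\Delta}\theta^\Delta)=O(N^{d/2-\gamma})$. So some record has probability $\gg N^{-d/2+\gamma}$.

Let $g\in U_n$ act by $y_{n-1}\mapsto y_{n-1}+M$. It lies in the $(n-1)$-th term of the lower central series, so $|g|\ll M^{1/(n-1)}=N^\kappa$. We have
\[
Q\circ g=y_{n-1}q+MF,\qquad q\circ g=F-x_0^n/M,\qquad(y_{n-1}P)\circ g=y_{n-1}P+MP
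\]
for $P=1$ and $P=x_i^b$, and $g$ fixes the other elements of $\mathcal S$. Every term multiplied by $M$ has been recorded exactly. So the record determines the restriction of each $gw_i$ to $\mathcal P$ up to $O(\delta)$, and it determines $gl$ exactly.

Let $z\in G$ be one value of $S_N$ with the most likely record, and put $h=(gz)^{-1}$. Then $|h|\ll N^\kappa$. If $\delta$ is small enough, $gS_Nh\in B$ whenever that record occurs.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{counter}]
(a) and (b). Consider the tuples of $\dim(\g/\g_2)+2$ points of $G$ with positive weights that define a non-degenerate probability measure with drift $X$. They form a locally compact space. The non-lattice condition says that $|\widehat{\mu_{ab}}|<1$ on every compact set of non-zero frequencies, so it defines a $G_\delta$ subset. This subset is dense by Kronecker's theorem, since after moving the points we can adjust the weights to restore the drift.

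Fix $\eps'>0$. For each $N_0$, consider the measures for which some $N\ge N_0$ and some $g,h$ satisfy
\[
|g|,|h|\le N^{\kappa+\eps'},\qquad\PP(gS_Nh\in B)>N^{-d/2+\gamma-\eps'} .
\]
They form an open set, which is dense by Proposition \ref{perturb}. By Baire's theorem, some non-lattice measure belongs to all these sets. Taking $n$ and then $k$ large makes $\kappa$ close to $1$ and $\gamma$ close to $\Delta/2$, which gives (a). Taking $n=2$ and $k=6$ gives step $4$ and $\gamma=\Delta/12$, whence (b).

(c) and (d). Choose $n,k$ with $\gamma>\kappa p$ for (c), and with $\gamma>2\kappa p$ for (d). Let $\mathcal M$ be the set of probability measures on $G$ with drift $X$ and $\int|x|^pd\mu\le|X|^p+1$. It is compact and metrizable in the weak topology. Mixing with $\delta_{e^X}$ makes the moment inequality strict, and mixing with a measure from (a) makes a measure non-lattice. So the non-lattice measures form a dense $G_\delta$ in $\mathcal M$. Discretizing and adjusting weights shows that the finitely supported non-degenerate $\mu_0$ with strict moment inequality are also dense.

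Given such a $\mu_0$ and a large $N$, let $\mu_1,g,h$ be provided by Proposition \ref{perturb}. Put $h'=he^{(N+2)X}$ and $t=N^{-\kappa p}/\log N$, and define
\[
\mu=(1-4t)\mu_1+t\big(\delta_g+\delta_{g^{-1}e^{2X}}+\delta_{h'}+\delta_{h'^{-1}e^{2X}}\big).
\]
This measure has drift $X$, and the new atoms contribute $O(1/\log N)$ to its $p$-th moment. So it belongs to $\mathcal M$ and is as close to $\mu_0$ as we wish. Also $(1-4t)^N\to1$. Prescribing the first step to be $g$, and in the second estimate the last step to be $h'$, we obtain for the $\mu$-walk
\[
\PP(S_{N+1}h\in B)\gg t\,N^{-d/2+\gamma},\qquad\PP\big(S_{N+2}e^{-(N+2)X}\in B\big)\gg t^2N^{-d/2+\gamma}.
\]
We have $tN^\gamma\to\infty$ in case (c), and $t^2N^\gamma\to\infty$ in case (d). Hence, for every $A$, the measures for which the quantity in (c), respectively (d), exceeds $A$ at some time form a dense open subset of $\mathcal M$. Baire's theorem concludes the proof.
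\end{proof}

\end{document}
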